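\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\MM}{\mathfrak M}
\newcommand{\NN}{\mathcal N}
\newcommand{\hh}{\mathbf h}
\newcommand{\mm}{\mathbf m}
\newcommand{\one}{\mathbf 1}
\newcommand{\ep}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}

\title{Almost sure discrepancy of the sequence $n^2\alpha$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

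\begin{abstract}
We determine the almost sure size of the discrepancy $\Delta_N$ of the points $n^2\alpha$ modulo one, $n\le N$. For a nondecreasing function $f$, one has $\Delta_N=O(\sqrt N f(N))$ for almost every $\alpha$ if and only if $\sum 1/(nf(n)^4)$ converges. The same criterion holds for each fixed interval, and for the discrepancy in every dimension. With a random linear term, the exponent $4$ becomes $6$. We also prove that in dimension one $\Delta_N/\sqrt N$ has a limit law, whose tail is of order $\lambda^{-4}$.
\end{abstract}

\maketitle

\section{Introduction}

Hardy and Littlewood began in 1914 the study of the sums
$$S_N(\alpha,\beta)=\sum_{n=1}^{N}e(n^2\alpha+n\beta),\qquad e(t)=e^{2i\pi t},$$
in connection with the distribution of $n^2\alpha$ modulo one \cite{HL}. This sequence is equidistributed for every irrational $\alpha$, and the speed of equidistribution has been investigated since the work of Behnke \cite{Beh}. Here we find this speed for almost every $\alpha$.

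\begin{definition}
Let $\T=\R/\Z$. A box of $\T^k$ is a product of $k$ arcs. The discrepancy of a sequence $(x_n)_{n\ge1}$ in $\T^k$ is
$$\Delta_N=\sup_{I\text{ box}}\big|\#\{n\le N: x_n\in I\}-N|I|\big|.$$
\end{definition}

For $x_n=n\alpha$, the almost sure size of $\Delta_N$ is given by an exact series test, due to Khintchine \cite{Kh} for $k=1$ and to Beck \cite{Beck} for all $k$. When $k=1$, Kesten \cite{Ke} found its size in measure. For $x_n=a_n\alpha\in\T$ with lacunary integers $a_n$, Philipp \cite{Ph} proved that the right order is $\sqrt{N\log\log N}$.

Between these two extremes much less is known (see \cite{AL}). For any increasing sequence of integers $a_n$, Baker \cite{Ba}, improving on Cassels and on Erd\H{o}s and Koksma, showed that almost surely
\begin{equation}\label{baker}
\Delta_N=O\big(\sqrt N(\log N)^{3/2+\ep}\big).
\end{equation}
For the squares, a theorem of Fiedler, Jurkat and K\"orner \cite{FJK} on $S_N(\alpha,0)$ shows that the exponent $3/2$ cannot be replaced by a number smaller than $1/4$. To our knowledge, the correct exponent has remained unknown. The estimates of \cite{FJK} and the Erd\H{o}s--Tur\'an inequality lower $3/2$ to $5/4$. But this inequality involves $\sum_{h\le \sqrt N}|S_N(h\alpha,0)|/h$, whose mean is already of order $\sqrt N\log N$. One has to find cancellation between the different values of $h$, uniformly in the interval $I$.

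\medskip

We treat two families of sequences in $\T^k$, each with its own exponent $r$:
\begin{align*}
\text{the pure case:}\quad &x_n=n^2\alpha, && r=4;\\
\text{the mixed case:}\quad &x_n=n^2\alpha+n\beta, && r=6.
\end{align*}
The parameters $\alpha,\beta\in\T^k$ are independent and uniformly distributed. For a nondecreasing function $f:[1,+\infty)\to(0,+\infty)$, we set
$$\Sigma_r(f)=\sum_{n\ge1}\frac1{nf(n)^r}.$$
Our first theorem is the quadratic counterpart of the theorems of Khintchine and Beck.

\begin{theorem}\label{main}
Let $k\ge1$. In both cases the following holds.
\begin{enumerate}
\item If $\Sigma_r(f)<+\infty$, then almost surely $\Delta_N=o(\sqrt Nf(N))$.
\item If $\Sigma_r(f)=+\infty$, then almost surely $\displaystyle\limsup_{N\to+\infty}\frac{\Delta_N}{\sqrt Nf(N)}=+\infty$.
\end{enumerate}
\end{theorem}

So for the squares the exponent $3/2$ in \eqref{baker}, or in its $k$-dimensional version, can be replaced by $1/4$ and by nothing smaller. The new statement is (i). Item (ii) follows at once from \cite{FJK} and from the work of Fedotov and Klopp \cite{FK}.

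The same test applies to each interval separately, and more generally to each function of bounded variation.

\begin{theorem}\label{fixed}
Let $g:\T\to\R$ have bounded variation and mean zero, and suppose that $g$ does not vanish almost everywhere. For almost every $\alpha\in\T$,
$$\limsup_{N\to+\infty}\frac1{\sqrt Nf(N)}\Big|\sum_{n\le N}g(n^2\alpha)\Big|=
\begin{cases}\ 0&\text{if }\Sigma_4(f)<+\infty,\\ +\infty&\text{if }\Sigma_4(f)=+\infty.\end{cases}$$
\end{theorem}

For $g(t)=\{t\}-1/2$, the sum is the error term in the count of lattice points under the parabola $y=\alpha x^2$. For a fixed $g$, the results of Aistleitner, Berkes and Seip \cite{ABS} on general sequences give the upper bound $\sqrt N(\log N)^{1/2+\ep}$.

Our last theorem describes the discrepancy at a given time $N$.

\begin{theorem}\label{law}
\leavevmode
\begin{enumerate}
\item In both cases, for all $N\ge1$ and $\lambda>0$,
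$$\PP\Big(\max_{n\le N}\Delta_n>\lambda\sqrt N\Big)\le C_k\,\lambda^{-r}.$$
\item In the pure case with $k=1$, $\Delta_N/\sqrt N$ converges in law to a random variable $\Delta_\infty$, and $\PP(\Delta_\infty>\lambda)\asymp\lambda^{-4}$ for $\lambda\ge1$.
\end{enumerate}
\end{theorem}

The limit law of $|S_N(\alpha,0)|/\sqrt N$ is due to Jurkat and Van Horne \cite{JvH}, and Marklof \cite{Ma} obtained a limit law for the counting error in one fixed interval. We rely on Marklof's theorem. What we add is the uniformity in the interval.

\medskip

The method comes from the work of Seuret and Ubis \cite{SU} on Riemann's series $\sum n^{-s}e(n^2x)$. They cut the series into smooth pieces and apply Poisson summation at the convergents of $x$. The large values are then carried by one Gauss sum and decided by a Diophantine condition. The dual sum, for which pointwise bounds are too weak, is estimated in the mean.

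We follow this scheme for all the multiples $h\alpha$ at once. Their Diophantine conditions are seldom met together. Their dual sums come multiplied by Jacobi symbols, which cancel on average over the denominator of the convergent. The way we use this cancellation is modelled on the treatment of maximal character sums by Montgomery and Vaughan \cite{MV}.

\medskip

Section \ref{sec2} fixes the notations and states the main estimate, which concerns a dyadic block of frequencies $h$. In Section \ref{sec3} we study these blocks at rational points. We bound their mean in Section \ref{sec4} and their large values in Section \ref{sec5}. Theorem \ref{main} is proved in Section \ref{sec6}, and the other two theorems in Section \ref{sec7}.

\medskip

We expect a limit law also for $k\ge2$ and in the mixed case, but we do not prove it. For $x_n=n^d\alpha$ with $d\ge3$, the exact order of $\Delta_N$ remains open.

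\section{Notations and first properties}\label{sec2}

The constants implied by $\ll$ and $O$ may depend on $k$ and on $\ep$, an arbitrarily small positive number which can change from line to line. We write $h\sim H$ for $H\le h<2H$, and a star restricts a sum to the reduced residues.

The quantity $\|X\|_{r,\infty}=\sup_{\lambda>0}\lambda\,\PP(|X|>\lambda)^{1/r}$ is equivalent to a norm, since $r>1$. Thus $\|\sum_iX_i\|_{r,\infty}\ll\sum_i\|X_i\|_{r,\infty}$, whatever the number of terms.

We use the following form of the Hardy--Littlewood estimate \cite[Theorem 6]{FJK}: if $(a,q)=1$ and $|\alpha-a/q|\le q^{-2}$, then for all $n$ and $\beta$,
\begin{equation}\label{HL}
|S_n(\alpha,\beta)|\ll \frac n{\sqrt q}+\sqrt q .
\end{equation}

Let $G(a,q)=\sum_{b \bmod q}e(ab^2/q)$. Its modulus is at least $\sqrt q$ when $q$ is odd. By periodicity and \eqref{HL}, one has $\sum_{n\le t}e(an^2/q)=tG(a,q)/q+O(\sqrt q)$ for every integer $a$. Partial summation then gives, for $v\in C^1[0,1]$ and real $M\ge1$,
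\begin{equation}\label{major}
\sum_{n\le M}v\Big(\frac nM\Big)e\Big(\frac{an^2}q\Big)=\frac{M\,G(a,q)}q\int_0^1v(t)\,dt+O\big(\sqrt q\,\|v\|_{C^1}\big).
\end{equation}

For real $N\ge1$, set
$$Z_N(\alpha)=\frac1{\sqrt N}\,\sup_\beta\,\max_{n\le N}|S_n(\alpha,\beta)|.$$
Because of the supremum over $\beta$, the sum of $e(n^2\alpha+n\beta)$ over any set of at most $N$ consecutive integers is bounded by $\sqrt NZ_N(\alpha)$. We also set
$$\MM(Q,\delta)=\{\alpha\in\T:\ |q\alpha-a|\le\delta\text{ for some coprime }a,q\text{ with }1\le q\le Q\}.$$
This set has measure at most $2Q\delta$.

\begin{lemma}\label{height}
There is an absolute constant $C$ such that every irrational $\alpha$ with $Z_N(\alpha)>\lambda$ belongs to $\MM(CN\lambda^{-2},CN^{-1}\lambda^{-2})$. In particular $\PP(Z_N>\lambda)\ll\lambda^{-4}$ and $\E Z_N\ll1$.
\end{lemma}

\begin{proof}
Take the consecutive convergents $p_j/q_j$ and $p_{j+1}/q_{j+1}$ of $\alpha$ with $q_j\le N<q_{j+1}$. Applying \eqref{HL} to each of them, one gets $Z_N(\alpha)^2\ll\min(N/q_j,\,q_{j+1}/N)$. Hence $q_j\ll N\lambda^{-2}$ and $|q_j\alpha-p_j|<1/q_{j+1}\ll N^{-1}\lambda^{-2}$.
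\end{proof}

The discrepancy will be reduced to sums over one dyadic range of one coordinate of the frequency. The other coordinates only produce a random shift.

\begin{definition}\label{defblock}
Let $\alpha,\beta,\gamma,\gamma'$ be independent and uniform on $\T$. We consider four families $(\alpha_h,\beta_h)_{h\ge1}$:
\begin{align*}
&\text{(a)}\ \ (h\alpha,0), &&\text{(b)}\ \ (h\alpha+\gamma,0), &&\text{with } r=4;\\
&\text{(c)}\ \ (h\alpha,h\beta), &&\text{(d)}\ \ (h\alpha+\gamma,h\beta+\gamma'), &&\text{with } r=6.
\end{align*}
Given integers $N$ and $H$ with $1\le H\le N^{2/3}$, and fixed complex numbers $|c_h|\le1$, the associated block is
$$B_H=\max_{n\le N}\ \sup_{y\in\T}\ \Big|\frac1{H\sqrt N}\sum_{h\sim H}c_h\,e(hy)\,S_n(\alpha_h,\beta_h)\Big|.$$
\end{definition}

The next three sections are devoted to the following estimate.

\begin{proposition}\label{block}
There is an absolute constant $c>0$ such that $\|B_H\|_{r,\infty}\ll H^{-c}$ for the four families, uniformly in $N$ and in the numbers $c_h$.
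\end{proposition}

We also need a smooth version of the blocks. A weight $w\in C^5(\R)$ is called admissible if it is supported in $[0,1]$ and $|w^{(j)}|\le1$ for $0\le j\le5$. For a weight $w$, we write
$$T(\alpha,\beta)=\frac1{\sqrt N}\sum_{n}w\Big(\frac nN\Big)e(n^2\alpha+n\beta),\qquad T(\alpha)=T(\alpha,0),$$
$$B_H^w=\sup_{y\in\T}\Big|\frac1H\sum_{h\sim H}c_h\,e(hy)\,T(\alpha_h,\beta_h)\Big|.$$

Finally, the divisor bound gives
\begin{equation}\label{squares}
\#\{h_1,h_2,h_3,h_4\sim H:\ h_1h_2h_3h_4\text{ is a square}\}\ll H^{2+\ep}.
\end{equation}

\section{Summation formula at rational points}\label{sec3}

In this section $w$ is admissible. Its Fourier transform $\widehat w(\xi)=\int w(t)e(-t\xi)\,dt$ therefore satisfies
\begin{equation}\label{decay}
|\widehat w(\xi)|+|\xi\,\widehat w'(\xi)|\ll(1+|\xi|)^{-4}.
\end{equation}

\subsection{Poisson summation}
We denote by $\big(\frac aq\big)$ the Jacobi symbol, and by $a^{-1}$ the inverse of $a$ modulo $q$.

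\begin{lemma}\label{poisson}
Let $q$ be odd and $(a,q)=1$. Then
$$T\Big(\frac aq\Big)=\omega_q\Big(\frac aq\Big)\,U_q\big(-(4a)^{-1}\big),\qquad
U_q(u)=\sqrt{\frac Nq}\,\sum_{m\in\Z}\widehat w\Big(\frac{mN}q\Big)e\Big(\frac{um^2}q\Big),$$
where $\omega_q\in\{1,i\}$ depends only on $q$.
\end{lemma}

\begin{proof}
Poisson summation in each residue class modulo $q$ yields
$$T\Big(\frac aq\Big)=\frac{\sqrt N}q\sum_{m\in\Z}\widehat w\Big(\frac{mN}q\Big)\sum_{b\bmod q}e\Big(\frac{ab^2+mb}q\Big).$$
After completing the square, the inner sum equals $e(-(4a)^{-1}m^2/q)\,G(a,q)$, and $G(a,q)=\omega_q\big(\frac aq\big)\sqrt q$.
\end{proof}

\subsection{Cancellation between the Gauss sums}
The fourth moment of $T$ on $\T$ can be as large as $\log N$, which is too much when $H$ is small. At a rational with denominator at most $NH$, however, the dual sum $U_q$ has essentially $O(H)$ terms. This is why the losses below depend on $H$ only.

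\begin{proposition}\label{rational}
Let $H$ be real, with $1/2<H\le N^{2/3}$, and let $|c_h|\le1$. Set
$$F(p,q)=\sup_{y\in\T}\Big|\frac1H\sum_{h\sim H,\ (h,q)=1}c_h\,e(hy)\,T\Big(\frac{hp}q\Big)\Big|.$$
Then
$$\sum_{\substack{q\le NH\\ q\text{ odd}}}\ \sideset{}{^*}\sum_{p\bmod q}F(p,q)\ll N^2H^{17/9}.$$
\end{proposition}

\begin{proof}
For $q\le N$, Lemma \ref{poisson} and \eqref{decay} give $F(p,q)\ll\sqrt{N/q}$. These denominators contribute $O(N^2)$.

We split the others into ranges $Q<q\le2Q$, where $Q=NM$ and $M$ is a power of $2$ with $1\le M<H$. We claim that
\begin{equation}\label{fourth}
\mathcal F:=\frac1Q\sum_{\substack{Q<q\le2Q\\ q\text{ odd}}}\ \frac1q\ \sideset{}{^*}\sum_{p\bmod q}F(p,q)^4\ll\frac{H^{1/2+\ep}}M.
\end{equation}
By H\"older's inequality, each range then contributes $O(N^2M^{7/4}H^{1/8+\ep})$. The sum over $M$ is $O(N^2H^{15/8+\ep})$, which proves the proposition since $15/8<17/9$.

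\medskip

Let us prove \eqref{fourth}. By Lemma \ref{poisson}, with $u=-(4p)^{-1}$,
$$F(p,q)=\sup_y\Big|\frac1H\sum_{h\sim H}c_h\,e(hy)\Big(\frac hq\Big)U_q(uh^{-1})\Big|,$$
the terms with $(h,q)>1$ being zero. A trigonometric polynomial $P$ of degree less than $2H$ satisfies $\sup|P|^4\ll H\int_\T|P|^4$, by the Cauchy--Schwarz inequality applied to the coefficients of $P^2$. We use this bound, extend the sum over $u$ to all residues modulo $q$ by positivity, and expand the fourth power. This gives
\begin{equation}\label{expanded}
\mathcal F\ll\frac1{H^3}\sum_{\substack{h_1,\dots,h_4\sim H\\ h_1+h_2=h_3+h_4}}\ \sum_{\mm\in\Z^4}\ \Bigg|\frac1Q\sum_{\substack{Q<q\le2Q\\ q\text{ odd},\ q\mid D}}\Big(\frac{h_1h_2h_3h_4}q\Big)W_\mm(q)\Bigg|,
\end{equation}
where
\begin{align*}
D&=h_1h_2h_3h_4\Big(\frac{m_1^2}{h_1}+\frac{m_2^2}{h_2}-\frac{m_3^2}{h_3}-\frac{m_4^2}{h_4}\Big)\in\Z,\\
W_\mm(q)&=\frac{N^2}{q^2}\,\widehat w\Big(\frac{m_1N}q\Big)\widehat w\Big(\frac{m_2N}q\Big)\overline{\widehat w\Big(\frac{m_3N}q\Big)\widehat w\Big(\frac{m_4N}q\Big)}.
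\end{align*}
The first sum in \eqref{expanded} has $O(H^3)$ terms. By \eqref{decay}, for real $q\in[Q,2Q]$,
$$|W_\mm(q)|+Q|W_\mm'(q)|\ll\Omega(\mm):=M^{-2}\prod_{i=1}^4\Big(1+\frac{|m_i|}M\Big)^{-4}.$$

Fix $h_1,\dots,h_4$. By orthogonality and H\"older's inequality, the number of solutions of $D=0$ with all $|m_i|\le Y$ is at most $\int_\T|\sum_{|m|\le Y}e(m^2t)|^4dt\ll Y^{2+\ep}$. Taking $Y=2^jM$ and summing over $j\ge0$, one finds
\begin{equation}\label{diagonal}
\sum_{\mm:\,D=0}\Omega(\mm)\ll H^\ep.
\end{equation}
We now distinguish three kinds of terms in \eqref{expanded}.

\medskip

$\bullet$ If $D\ne0$, then $D$ has $O(H^\ep(1+|\mm|)^\ep)$ divisors. These terms contribute $O(H^\ep M^2/Q)=O(H^\ep M/N)$.

\medskip

$\bullet$ The terms for which $D=0$ and $h_1h_2h_3h_4$ is a square contribute $O(H^{-1+\ep})$, by \eqref{squares} and \eqref{diagonal}.

\medskip

$\bullet$ Suppose that $D=0$ and that $h_1h_2h_3h_4$ is not a square. The Jacobi symbol, extended by zero to even $q$, is then a nonprincipal character modulo $4h_1h_2h_3h_4$. By the P\'olya--Vinogradov inequality and partial summation, the sum over $q$ is $O(H^{2+\ep}\Omega(\mm))$. By \eqref{diagonal}, these terms contribute $O(H^{2+\ep}/(NM))$.

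\medskip

Since $M\le H$ and $N\ge H^{3/2}$, each of the three bounds is $O(H^{1/2+\ep}/M)$.
\end{proof}

\section{Bounds in the mean for the blocks $B_H$}\label{sec4}

\begin{proposition}\label{smooth}
For every admissible weight and for the four families, $\E B_H^w\ll H^{-1/108}$.
\end{proposition}

\begin{proof}
$\bullet$ \emph{Family} (a). Here $B_H^w$ is a function of $\alpha$. Put $X=NH$, and let us first show that
\begin{equation}\label{farey}
\sum_{\substack{q\le X\\ q\text{ odd}}}\ \sideset{}{^*}\sum_{p\bmod q}B_H^w(p/q)\ll X^2H^{-1/9}.
\end{equation}
We sort the terms of $B_H^w(p/q)$ according to $d=(h,q)<2H$. Writing $h=dh'$ and $q=dq'$, one has $hp/q=h'p/q'$ with $h'\sim H/d$, $q'\le NH/d$ and $(h',q')=1$. The terms with a given $d$ are thus bounded by $d^{-1}F(p,q')$, where $F$ is formed with $H/d$ and the coefficients $c_{dh'}$. Each reduced residue modulo $q'$ comes from at most $d$ residues $p$ modulo $q$. So by Proposition \ref{rational} the left side of \eqref{farey} is $\ll\sum_dN^2(H/d)^{17/9}$, as required.

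Next we approximate $\alpha$ by such fractions. Let $\eta=H^{-1/27}$ and
$$\mathcal E=\MM\big(\sqrt\eta X,\,1/X\big)\cup\MM\big(\eta X,\,1/(\sqrt\eta X)\big).$$
This set has measure at most $4\sqrt\eta$. Since $\|B_H^w\|_2\le\|T\|_2\le1$, its contribution to $\E B_H^w$ is $O(\eta^{1/4})$.

Let $\alpha\notin\mathcal E$ be irrational, and let $q_j\le X<q_{j+1}$ be denominators of its convergents. The first set in $\mathcal E$ forces $q_j>\sqrt\eta X\ge1$, and then the second one forces $q_{j-1}>\eta X$. One of $q_{j-1}$ and $q_j$ is odd. Hence there is a reduced fraction $p/q$, with $q\le X$ odd, such that $|\alpha-p/q|\le(\eta X)^{-2}$. By partial summation, for $h\sim H$,
$$|T(h\alpha)-T(hp/q)|\ll\frac{HN^2}{(\eta X)^2}\,Z_N(h\alpha)=\frac{Z_N(h\alpha)}{\eta^2H}.$$
Using \eqref{farey} and Lemma \ref{height}, we obtain
$$\E B_H^w\ll\eta^{1/4}+\eta^{-2}H^{-1/9}+\eta^{-2}H^{-1}\ll H^{-1/108}.$$

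\medskip

$\bullet$ \emph{The other families}. Write $T_h=T(\alpha_h,\beta_h)$. Expanding the square gives
$$(B_H^w)^2\le\frac1{H^2}\sum_{|l|<H}|A_l|,\qquad A_l=\sum_{h,\,h+l\sim H}c_{h+l}\overline{c_h}\,T_{h+l}\overline{T_h}.$$
One has $\E|A_0|\le H$. It is enough to prove that
\begin{equation}\label{corr}
\sum_{l\ne0}\E|A_l|^2\ll H^{2+\ep},
\end{equation}
for then $\E(B_H^w)^2\ll H^{-1/2+\ep}$ by the Cauchy--Schwarz inequality.

The left side of \eqref{corr} is at most $N^{-2}\sum\NN(\hh)$, where the sum runs over the quadruples $\hh=(h_1,h_2,h_3,h_4)=(h+l,h',h,h'+l)$ with entries $\sim H$ and $l\neq0$. Here $\NN(\hh)$ counts the solutions $1\le n_i\le N$ of
\begin{equation}\label{quadric}
h_1n_1^2+h_2n_2^2=h_3n_3^2+h_4n_4^2
\end{equation}
which satisfy a second equation, depending on the family.

For (b), integration in $\gamma$ gives $n_1^2+n_2^2=n_3^2+n_4^2$. With $s=h-h'$, eliminating $n_4$ leads to
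$$sn_1^2-ln_2^2=(s-l)n_3^2 .$$
Since $l\ne0$, one always has $\NN(\hh)\le N^2$. We use this bound for the $O(H^2)$ quadruples with $s\in\{0,l\}$. For the others we fix $n_3$, and recall that for nonzero integers $a,b,t$, the equation $ax^2+by^2=t$ has $O((|abt|N)^\ep)$ solutions with $1\le x,y\le N$ (see \cite[Lemma 3.5]{VW}). Hence $\NN(\hh)\ll N^{1+\ep}$, and \eqref{corr} follows because $H\le N^{2/3}$.

For (c) and (d), integration in $\beta$ gives $h_1n_1+h_2n_2=h_3n_3+h_4n_4$. Multiply \eqref{quadric} by $h_1+h_2=h_3+h_4$ and subtract the square of this linear equation. The result is
$$h_1h_2(n_1-n_2)^2=h_3h_4(n_3-n_4)^2.$$
So $\NN(\hh)\le2N^2$ in all cases. If $h_1h_2h_3h_4$ is not a square, the four $n_i$ must be equal, and $\NN(\hh)=N$. Now \eqref{corr} follows from \eqref{squares}.
\end{proof}

It remains to remove the weight and to insert the maximum over $n$.

\begin{proposition}\label{mean}
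There is an absolute constant $c_0>0$ such that $\E B_H\ll H^{-c_0}$ for the four families.
\end{proposition}

\begin{proof}
Let $K=\lceil H^{1/756}\rceil\le N$. For $2\le j\le K$, choose a smooth function $w_j$ supported in $[0,j/K]$, equal to $1$ on $[1/K,(j-1)/K]$, monotone on each of the two remaining intervals, and with $\|w_j\|_{C^5}\ll K^5$. Put $w_0=w_1=0$.

Let $n\le N$ and $j=\lfloor nK/N\rfloor$. The difference between $S_n(\alpha_h,\beta_h)$ and the sum weighted by $w_j$ consists of at most three sums, each over at most $2N/K$ consecutive integers, with monotone weights in $[0,1]$. Therefore
$$B_H\ll\sum_{j\le K}B_H^{w_j}+\frac1{H\sqrt K}\sum_{h\sim H}Z_{2N/K}(\alpha_h).$$
Proposition \ref{smooth} and Lemma \ref{height} give $\E B_H\ll K^6H^{-1/108}+K^{-1/2}\ll K^{-1/2}$.
\end{proof}

\section{Large values of the blocks $B_H$}\label{sec5}

Two multiples of $\alpha$ are rarely well approximable at the same scale. The next lemma is an overlap estimate of the kind introduced by Duffin and Schaeffer \cite{DS}.

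\begin{lemma}\label{pairs}
For the four families and all $Q,\delta>0$,
$$\frac1{H^2}\sum_{h,h'\sim H}\PP\big(\alpha_h\in\MM(Q,\delta),\ \alpha_{h'}\in\MM(Q,\delta)\big)\ll(Q\delta)^2+Q\delta H^{-1/2}.$$
\end{lemma}

\begin{proof}
For (b) and (d) this is clear, because $\alpha_h$ and $\alpha_{h'}$ are independent when $h\ne h'$.

Let now $\alpha_h=h\alpha$. The real numbers $\alpha$ with $h\alpha\in\MM(Q,\delta)$ form a union of intervals with centres $a/(qh)$ and radii $\delta/(qh)$, where $q\le Q$ and $(a,q)=1$. We add up the lengths of the intersections of an interval attached to $h$ with an interval attached to $h'$, counting the pairs modulo integer translations.

\medskip

$\bullet$ \emph{Distinct centres}. Fix $q$ and $q'$, and suppose for instance that $u=qh\le v=q'h'$. If the intervals meet, then $0<|av-a'u|\le2\delta v$. The integer $av-a'u$ is a multiple of $(u,v)$, and each value comes from at most $(u,v)$ pairs. So there are at most $4\delta v$ pairs, each with an intersection of length at most $2\delta/v$. The sum over $q$ and $q'$ is at most $8(Q\delta)^2$.

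\medskip

$\bullet$ \emph{Equal centres}. Let $b/s$ be the common centre, in lowest terms, and let $d=(s,h)$ and $d'=(s,h')$. Then $q=s/d$ and $q'=s/d'$. Hence $s\le Q\min(d,d')$, and the intersection has length at most $2\delta\min(d,d')/(sH)$. There are at most $s$ choices for $b$, and $s$ is a multiple of $\operatorname{lcm}(d,d')$. The total is therefore at most
$$\frac{2Q\delta}H\sum_{d\mid h,\ d'\mid h'}\frac{\min(d,d')^2}{\operatorname{lcm}(d,d')}\le\frac{2Q\delta}H\sum_{d\mid h,\ d'\mid h'}(d,d')\ll Q\delta H^{-1+\ep}\,(h,h').$$
The average of $(h,h')$ over $h,h'\sim H$ is $O(\log 2H)$, and the lemma follows.
\end{proof}

\begin{proposition}\label{tail}
For the four families and all $\lambda>0$,
$$\PP(B_H>\lambda)\ll\lambda^{-r}\big(\lambda^{-4}+H^{-1/2}\big).$$
\end{proposition}

\begin{proof}
Let $Y_h=N^{-1/2}\max_{n\le N}|S_n(\alpha_h,\beta_h)|$, and let $\nu(t)$ be the proportion of the integers $h\sim H$ for which $Y_h>t$. We claim that
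\begin{equation}\label{nu}
\E\,\nu(t)^2=\frac1{H^2}\sum_{h,h'\sim H}\PP(Y_h>t,\ Y_{h'}>t)\ll t^{-r}\big(t^{-4}+H^{-1/2}\big).
\end{equation}
Since $Y_h\le Z_N(\alpha_h)$, for (a) and (b) this follows from Lemmas \ref{height} and \ref{pairs}.

For (c) and (d), we use in addition the Carleson--Hunt inequality \cite{Hu}
$$\int_\T\max_{n\le N}\Big|\sum_{m\le n}a_me(mx)\Big|^2dx\ll\sum_{m\le N}|a_m|^2 .$$
Conditionally on $(\alpha,\gamma)$, the variable $\beta_h$ is uniform, so the event $Y_h>t$ has conditional probability $O(t^{-2})$. Thus
$$\PP(Y_h>t,\ Y_{h'}>t)\ll t^{-2}\,\PP\big(Z_N(\alpha_h)>t,\ Z_N(\alpha_{h'})>t\big),$$
and the same two lemmas give \eqref{nu} with $r=6$.

Now
$$B_H\le\frac1H\sum_{h\sim H}Y_h=\int_0^{+\infty}\nu(t)\,dt\le\frac\lambda2+\int_{\lambda/2}^{+\infty}\nu(t)\,dt.$$
By \eqref{nu} and Minkowski's inequality, the last integral has $L^2$ norm $\ll\lambda^{1-r/2}(\lambda^{-4}+H^{-1/2})^{1/2}$. Chebyshev's inequality finishes the proof.
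\end{proof}

\begin{proof}[Proof of Proposition \ref{block}]
If $\lambda\le H^{c_0/10}$, Proposition \ref{mean} and Markov's inequality give
$$\lambda^r\,\PP(B_H>\lambda)\ll\lambda^{r-1}H^{-c_0}\le H^{-c_0/2}.$$
For larger $\lambda$, Proposition \ref{tail} bounds the same quantity by $O(H^{-2c_0/5}+H^{-1/2})$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec6}

\subsection{From the blocks to the discrepancy}
We return to a pure or mixed sequence $(x_n)$ in $\T^k$. For $H\in\{1,2,4,\dots\}$, let $P_H$ be the Fourier projection onto the frequencies $\hh\in\Z^k$ with $\|\hh\|_\infty<H$, and set
$$R_{N,H}=\max_{n\le N}\ \sup_{I\text{ box}}\ \Big|\sum_{m\le n}(\one_I-P_H\one_I)(x_m)\Big|.$$
In particular $R_{N,1}=\max_{n\le N}\Delta_n$.

\begin{proposition}\label{remainder}
One has $\|R_{N,H}\|_{r,\infty}\ll H^{-c/2}\sqrt N+H^kN^{1/3}$.
\end{proposition}

\begin{proof}
The complement of a box is a disjoint union of at most $k$ boxes, and $P_H1=1$. Up to a factor $k$, it is thus enough to bound the sums from above, without the absolute value.

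Let $L=\lfloor N^{2/3}\rfloor$. We use Selberg's majorant \cite[Chapter 1]{Mo}: there is a real trigonometric polynomial $V$ of degree at most $L$, with $\widehat V(0)=1/(2L+2)$ and $|\widehat V(h)|\ll1/|h|$ for $h\ne0$, such that for every arc $[a,b]$,
$$\one_{[a,b]}(t)\le b-a+V(t-b)+V(a-t).$$
Multiplying these majorants over the $k$ sides of $I$, we get a polynomial $\Phi\ge\one_I$ with $\|\Phi-\one_I\|_1\ll1/L$. Therefore
$$\one_I-P_H\one_I\le\Phi-P_H\Phi+O(H^k/L).$$
The last term contributes $O(H^kN^{1/3})$.

We sort the frequencies $\hh$ of $\Phi-P_H\Phi$ according to the power of two $H'\in[H,L]$ such that $\|\hh\|_\infty\sim H'$, the first index $i$ with $|h_i|\sim H'$, and the sign of $h_i$. By conjugation we may take this sign positive. Fix also the vector $\hh'$ formed by the other coordinates, and denote by $\alpha^{(j)},\beta^{(j)}$ the coordinates of $\alpha$ and $\beta$, with $\beta=0$ in the pure case. Then
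$$\sum_{m\le n}e(\hh\cdot x_m)=S_n\big(h_i\alpha^{(i)}+\gamma,\ h_i\beta^{(i)}+\gamma'\big),$$
where $\gamma=\sum_{j\ne i}h_j\alpha^{(j)}$ and $\gamma'=\sum_{j\ne i}h_j\beta^{(j)}$. This is family (a) or (c) if $\hh'=0$, and family (b) or (d) otherwise.

The $i$-th factor of $\widehat\Phi(\hh)$ is $\widehat V(h_i)e(-h_ib)+\widehat V(-h_i)e(-h_ia)$. The product of the other factors does not depend on $h_i$, and is $O(\rho(\hh'))$ with $\rho(\hh')=\prod_{j\ne i}(1+|h_j|)^{-1}$. So the sum over $h_i$ is bounded by $O(\rho(\hh')\sqrt N)$ times the sum of two blocks $B_{H'}$, which depend neither on $I$ nor on $n$.

The sum of $\rho(\hh')$ over $\|\hh'\|_\infty<2H'$ is $O((\log2H')^{k-1})$. By Proposition \ref{block}, the total contribution to $\|R_{N,H}\|_{r,\infty}$ is
\[
\ll\sqrt N\sum_{H'\ge H}(H')^{-c}(\log2H')^{k-1}\ll H^{-c/2}\sqrt N.\qedhere
\]
\end{proof}

The case $H=1$ is item (i) of Theorem \ref{law}.

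\subsection{The convergent case}
Assume that $\Sigma_r(f)<+\infty$. By monotonicity, $\sum_jf(2^j)^{-r}<+\infty$. For every $\delta>0$, we have just shown that
$$\PP\Big(\max_{n\le2^{j+1}}\Delta_n>\delta\,2^{j/2}f(2^j)\Big)\ll\delta^{-r}f(2^j)^{-r}.$$
By the Borel--Cantelli lemma, almost surely $\Delta_N\le\delta\sqrt Nf(N)$ for all large $N$. Letting $\delta$ tend to $0$ along a sequence proves item (i).

\subsection{The divergent case}
Koksma's inequality, applied to the first coordinate, gives $|S_N(\alpha^{(1)},\beta^{(1)})|\ll\Delta_N$. If $\Sigma_r(f)=+\infty$, then almost surely
$$\limsup_{N\to+\infty}\frac{|S_N(\alpha^{(1)},\beta^{(1)})|}{\sqrt Nf(N)}=+\infty.$$
This is \cite[Theorem 2]{FJK} in the pure case and \cite[Theorem 0.1]{FK} in the mixed case. Item (ii) follows.

\section{Proof of Theorems \ref{fixed} and \ref{law}}\label{sec7}

From now on $k=1$ and $x_n=n^2\alpha$.

\subsection{Lower bound for a fixed function}
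The convergent case of Theorem \ref{fixed} follows from Theorem \ref{main} and Koksma's inequality. For the divergent case, we produce large values of the low frequencies of $g$, and then show that the high frequencies seldom cancel them. Fix $h_0\ge1$ with $\widehat g(h_0)\ne0$, and a power of two $H>h_0$.

\begin{lemma}\label{resonance}
There is $\kappa>0$, depending on $g$ but not on $H$, with the following property. If $q$ is odd and $|\alpha-p/q|=M^{-2}$ with $M\ge1$, then
$$\max_{n\le M}\Big|\sum_{m\le n}P_Hg(m^2\alpha)\Big|\ge\frac{\kappa M}{\sqrt q}-O_{g,H}(\sqrt q).$$
\end{lemma}

\begin{proof}
Write $\alpha=p/q+\sigma M^{-2}$ with $\sigma=\pm1$, and let $v(t)=t\,e(-\sigma h_0t^2)$. By \eqref{major}, for $|h|<H$,
$$\sum_{m\le M}v\Big(\frac mM\Big)e(hm^2\alpha)=\frac{M\,G(hp,q)}q\int_0^1t\,e\big(\sigma(h-h_0)t^2\big)\,dt+O_H(\sqrt q).$$
The integral equals $1/2$ if $h=h_0$, and $0$ otherwise. Hence
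$$\Big|\sum_{m\le M}v\Big(\frac mM\Big)P_Hg(m^2\alpha)\Big|\ge\frac{|\widehat g(h_0)|M}{2\sqrt q}-O_{g,H}(\sqrt q).$$
Since $\|v\|_{C^1}\ll h_0$, partial summation gives the result.
\end{proof}

Assume that $\Sigma_4(f)=+\infty$. By the Abel--Dini theorem, the series still diverges if $f(t)$ is multiplied by $(\sum_{n\le t}n^{-1}f(n)^{-4})^{1/4}$, which increases to infinity. So we may suppose that $f\to+\infty$, and it is enough to show that the upper limit in Theorem \ref{fixed} is almost surely positive. Set
$$\lambda_j=f(8^j),\qquad J=\{j\ge1:\ 4\le\lambda_j\le2^j\},\qquad N_j=\lceil2^j\lambda_j^2\rceil,\qquad\Lambda_i=\sum_{j\in J,\ j\le i}\lambda_j^{-4}.$$
Then $\Lambda_i\to+\infty$, and $N_j\le8^j$ for $j\in J$. We call $j\in J$ \emph{resonant} if there is a reduced fraction $p/q$ with
\begin{equation}\label{resonant}
q\text{ odd},\qquad2^j\le q<2^{j+1},\qquad N_j^{-2}<|\alpha-p/q|\le4N_j^{-2}.
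\end{equation}
There is at most one such fraction, because $\lambda_j\ge4$.

To count the resonant indices we use the following theorem \cite{ABH}. Let $\psi:\N\to[0,1/2]$ be such that $\Psi(Q)=\sum_{q\le Q}2\varphi(q)\psi(q)/q$ tends to infinity. Then for almost every $\alpha$, the number of reduced fractions with $q\le Q$ and $|\alpha-p/q|\le\psi(q)/q$ is asymptotic to $\Psi(Q)$.

Take $\psi(q)=4qN_j^{-2}$ for odd $q\in[2^j,2^{j+1})$ with $j\in J$, and $\psi(q)=0$ otherwise. We apply the theorem to $\psi$ and to $\psi/4$, and subtract. It follows that almost surely, for all large $i$, at least $c_1\Lambda_i$ indices $j\le i$ are resonant, where $c_1>0$ is absolute.

Under \eqref{resonant}, the number $M$ of Lemma \ref{resonance} lies in $[N_j/2,N_j)$. Thus $M/\sqrt q\ge\lambda_j\sqrt{N_j}/3$, while $q\le N_j$. Since $\lambda_j\to+\infty$, every large resonant $j$ satisfies
\begin{equation}\label{low}
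\max_{n\le N_j}\Big|\sum_{m\le n}P_Hg(m^2\alpha)\Big|\ge\frac\kappa4\,\lambda_j\sqrt{N_j}.
\end{equation}

Outside a countable set, $g$ is a constant plus an integral of indicator functions of arcs against the measure $dg$. For almost every $\alpha$, one therefore has
\begin{equation}\label{high}
\max_{n\le N_j}\Big|\sum_{m\le n}(g-P_Hg)(m^2\alpha)\Big|\le\Var(g)\,R_{N_j,H}.
\end{equation}
We call $j\in J$ \emph{bad} if the right side exceeds $\kappa\lambda_j\sqrt{N_j}/8$. By Proposition \ref{remainder}, for large $j$ this has probability $O_g(H^{-2c}\lambda_j^{-4})$. Fatou's lemma gives
$$\E\Big(\liminf_{i\to+\infty}\frac{\#\{j\le i:\ j\text{ is bad}\}}{\Lambda_i}\Big)\ll_gH^{-2c}.$$
Outside a set of measure $O_g(H^{-2c})$, this lower limit is less than $c_1$, so that infinitely many $j$ are resonant and not bad. For each large such $j$, \eqref{low} and \eqref{high} provide $n\le N_j$ with
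$$\Big|\sum_{m\le n}g(m^2\alpha)\Big|\ge\frac\kappa8\,\lambda_j\sqrt{N_j}\ge\frac\kappa8\,\sqrt n\,f(n).$$
These integers $n$ tend to infinity because $g$ is bounded. Letting $H\to+\infty$ completes the proof of Theorem \ref{fixed}.

\subsection{The limit law}
It remains to prove item (ii) of Theorem \ref{law}. We need a special case of the main theorem of \cite{Ma}: for every real trigonometric polynomial $\phi$ with mean zero, $N^{-1/2}\sum_{n\le N}\phi(n^2\alpha)$ converges in law. By the Cram\'er--Wold device, for each $H$ the vector $(N^{-1/2}S_N(h\alpha,0))_{1\le h<H}$ converges in law. So does
$$D_{N,H}=\frac1{\sqrt N}\sup_{I}\Big|\sum_{n\le N}\big(P_H\one_I(n^2\alpha)-|I|\big)\Big|,$$
which is a fixed continuous function of this vector.

One has $|\Delta_N/\sqrt N-D_{N,H}|\le R_{N,H}/\sqrt N$. By Proposition \ref{remainder}, for every $\delta>0$,
$$\lim_{H\to+\infty}\ \limsup_{N\to+\infty}\ \PP\big(|\Delta_N/\sqrt N-D_{N,H}|>\delta\big)=0.$$
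The laws of $\Delta_N/\sqrt N$ thus form a Cauchy sequence for the L\'evy--Prokhorov metric, and they converge. Item (i) gives $\PP(\Delta_\infty>\lambda)\ll\lambda^{-4}$.

For the lower bound, fix $\lambda\ge1$ and a small absolute constant $c_2>0$. Suppose that $|\alpha-p/q|\le1/(10N^2)$, where $p/q$ is reduced and $q\le c_2N\lambda^{-2}$ is odd. Then \eqref{major} gives $|S_N(\alpha,0)|\ge N/(2\sqrt q)$, so $\Delta_N\ge2\lambda\sqrt N$ by Koksma's inequality. These arcs are disjoint, and for large $N$ their total length is $\gg\lambda^{-4}$. Letting $N\to+\infty$, we conclude that $\PP(\Delta_\infty>\lambda)\gg\lambda^{-4}$.

\end{document}
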